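\documentclass[11pt, reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb,amsfonts}
\usepackage{hyperref}
\usepackage{geometry}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\hO}{\widehat{\mathcal O}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\bL}{{\mathbb L}}
\newcommand{\bM}{{\mathbb M}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\Bdr}{B_{\mathrm{dR}}^+}
\newcommand{\BBdr}{\mathbb B_{\mathrm{dR}}^+}
\newcommand{\rg}{\operatorname{R\Gamma}}
\newcommand{\et}{\mathrm{\acute{e}t}}
\newcommand{\ket}{\mathrm{k\acute{e}t}}
\newcommand{\proket}{\mathrm{prok\acute{e}t}}
\newcommand{\Frac}{\operatorname{Frac}}
\newcommand{\Tot}{\operatorname{Tot}}
\newcommand{\Def}{\operatorname{Def}}
\newcommand{\Spf}{\operatorname{Spf}}

\numberwithin{equation}{section}
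\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title{On the deformations of rigid analytic Calabi--Yau varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Bogomolov--Tian--Todorov theorem for smooth proper rigid analytic varieties over a $p$-adic field, with no K\"ahler hypothesis. The canonical bundle need not be torsion. We only ask that it be topologically torsion, which is the $p$-adic counterpart of the vanishing of the first Bott--Chern class. The theorem covers log Calabi--Yau pairs with rational coefficients, and it gives a convergent Kuranishi family over a polydisc. It fails if the canonical bundle is only numerically trivial. As an application, the versal deformation ring of a smooth proper variety in characteristic $p$ with torsion canonical bundle is regular after inverting $p$.
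\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix a prime $p$, a complete discretely valued extension $K$ of $\Q_p$ with perfect residue field, and a completed algebraic closure $C$ of $K$. The ring of integers of $C$ is $\cO_C$, and its maximal ideal is $\fm_C$. We write $\theta:\Bdr\to C$ for Fontaine's map. A choice of generator of $\Z_p(1)$ gives a generator $t$ of $\ker\theta$, and we use it to drop all Tate twists.

\subsection{Background}

The deformation theory of Calabi--Yau manifolds rests on the following theorem.

\begin{thm}[\cite{Bog,Tia,Tod,Ran,Kaw}]\label{classical}
A compact K\"ahler manifold whose real first Chern class vanishes has a smooth Kuranishi space.
\end{thm}

The canonical bundle of such a manifold is torsion, and the algebraic proofs use the degeneration of the Hodge--de Rham spectral sequence on a finite cover. Katzarkov, Kontsevich and Pantev \cite{KKP} isolated the formal part of the argument as a statement on Batalin--Vilkovisky algebras, and they extended the theorem to projective log Calabi--Yau pairs. See also Iacono--Manetti \cite{IM} and Iacono \cite{Iac}.

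Outside the K\"ahler class, the usual Calabi--Yau condition is the vanishing of the first Bott--Chern class. It says that the canonical bundle is unitary flat; see Tosatti \cite{Tos}. Two things change in this generality. The canonical bundle can have infinite order, as in the examples of Magn\'usson \cite{Mag}. Moreover, Theorem \ref{classical} becomes false, even for parallelizable manifolds, by examples of Nakamura \cite{Nak} and Ghys \cite{Ghy}.

Rigid analytic geometry has many examples of non-K\"ahler type, such as Hopf and Kodaira surfaces. Nevertheless, the Hodge--de Rham spectral sequence degenerates for every smooth proper rigid analytic variety, by Scholze \cite{Sch} and Bhatt--Morrow--Scholze \cite[Theorem 13.3]{BMS}. The logarithmic version is due to Diao--Lan--Liu--Zhu \cite{DLLZ2} over $K$ and to Shao \cite[Theorem 5.20]{Sha} over $C$. This raises the question whether Theorem \ref{classical} holds $p$-adically for the whole class of non-K\"ahler Calabi--Yau varieties. We show that it does.

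\subsection{Unobstructedness of rigid analytic Calabi--Yau varieties}

A line bundle will be called \emph{topologically torsion} if one of its positive powers has transition functions in $1+p^2\cO^+$. Over $\mathbb C_p$, this holds as soon as the line bundle has a formal model with numerically trivial reduction (Lemma \ref{model}), that is, a model metric of curvature zero. This is the condition that replaces unitary flatness.

Our main result is the following. The case $D=\varnothing$ is allowed.

\begin{thm}\label{main}
Let $X$ be a smooth proper rigid analytic variety over $C$, let $D=\sum D_i$ be a strictly normal crossing divisor, and put $\cT=T_X(-\log D)$. Assume that $K_X+\sum a_iD_i$ is topologically torsion for some rational numbers $0<a_i\le 1$.

(i) The differential graded Lie algebras $\rg(X,\cT)$ and $\rg(X,\bigwedge^\bullet\cT)[1]$ are homotopy abelian. In particular, the deformations of $(X,D)$ are unobstructed.

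(ii) The pair $(X,D)$ is the central fibre of a smooth proper family, with a relative strictly normal crossing divisor, over a polydisc of dimension $\dim_CH^1(X,\cT)$, such that the Kodaira--Spencer map at the origin is bijective.
\end{thm}

When $K_X+\sum a_iD_i$ is torsion, part (i) can be deduced from \cite{KKP} and the degeneration theorems quoted above by passing to a cyclic cover, although we know of no reference for this. The main work is in the case of infinite order, where no finite cover trivializes the bundle. This case occurs already for threefolds with $D=\varnothing$ (Proposition \ref{nontorsion}). The hypothesis cannot be weakened to numerical triviality: there is an obstructed threefold whose canonical bundle is flat and deforms to the trivial bundle (Proposition \ref{obstructed}).

The theorem has a consequence for algebraic varieties in characteristic $p$. Their lifts to characteristic $0$ are formal schemes, which need not be algebraizable.

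\begin{cor}\label{versal}
Let $k$ be an algebraically closed field of characteristic $p$, and let $X_0$ be a smooth proper variety over $k$ with torsion canonical bundle. If $R$ is the versal deformation ring of $X_0$ over $W(k)$, then $R[1/p]$ is regular (possibly zero).
\end{cor}

Ekedahl--Shepherd-Barron \cite{ESB} and Brantner--Taelman \cite{BT} obtain integral unobstructedness results under hypotheses on the de Rham and crystalline cohomology of $X_0$. Corollary \ref{versal} only concerns $R[1/p]$, but it needs no such hypothesis.

\subsection{Degeneration with topologically torsion coefficients}

The Hodge-theoretic input for Theorem \ref{main} is a $p$-adic version, in rank one, of Timmerscheidt's degeneration theorem for unitary local systems \cite{Tim}.

\begin{thm}\label{degeneration}
Let $X$ be a smooth proper rigid analytic variety over $C$ with a strictly normal crossing divisor $D=\sum D_i$. Let $F$ be a line bundle such that $F+\sum b_iD_i$ is topologically torsion for some rational numbers $0\le b_i<1$. Then $F$ has an integrable connection $\nabla$ with logarithmic poles along $D$ for which the spectral sequence
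$$E_1^{ij}=H^j(X,\Omega^i_X(\log D)\otimes F)\Rightarrow H^{i+j}\bigl(X,(\Omega^\bullet_X(\log D)\otimes F,\nabla)\bigr)$$
degenerates at $E_1$.
\end{thm}

An arbitrary connection will not do, even for $F=\cO_X$ on an elliptic curve. We find a suitable one as follows. The line bundle comes from a $C$-valued character of the fundamental group, as in the work of Deninger--Werner \cite{DW}, W\"urthen \cite{Wur} and Heuer \cite{Heu}. We lift this character to $\Bdr$ without leaving its Zariski closure over a finite extension of $\Q_p$. The cohomology of the lifted character is then free over $\Bdr$, and the connection is the Bockstein operator of the lift. We conclude by a dimension count with the functor $L\eta_t$ of \cite{BMS}. For constant coefficients, this use of $L\eta_t$ appears in Bosco \cite{Bos}, and the dimension count is that of Shao \cite[Section 5]{Sha}.

\subsection*{Notation and conventions}

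Unless we say otherwise, $X$ is a connected smooth proper rigid analytic variety of dimension $d$ over $C$, and $D=\sum D_i$ is a strictly normal crossing divisor on it. We regard $X$ as a log adic space in the sense of \cite{DLLZ1}, with the log structure defined by $D$, and we abbreviate $\Omega^i_{\log}=\Omega^i_X(\log D)$. Let $\nu:X_{\proket}\to X_{\et}$ be the projection from the pro-Kummer \'etale site, and let $\pi$ be the Kummer \'etale fundamental group of $X$. Almost mathematics refers to $\fm_C$. Tensor products and quotients of complexes are derived.

\section{Topologically torsion line bundles}

In this section we attach to $F+\sum b_iD_i$ a line bundle on $X_{\proket}$, and we compute its cohomology.

\begin{defn}
A line bundle $L$ on $X$ is \emph{topologically torsion} if the class of $L^{\otimes m}$ lies in the image of $H^1(X,1+p^2\cO_X^+)\to\operatorname{Pic}(X)$ for some $m\ge1$. For a line bundle $F$ and rational numbers $b_i$, we say that $F+\sum b_iD_i$ is topologically torsion if $F^{\otimes m}(\sum mb_iD_i)$ is so for some common denominator $m$ of the $b_i$.
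\end{defn}

\begin{lem}\label{model}
Suppose that $L$ extends to a line bundle $\mathfrak L$ on a formal model $\mathfrak X$ of $X$, and that the restriction of $\mathfrak L$ to the special fibre is torsion. Then $L$ is topologically torsion. If $C=\mathbb C_p$, it is enough that this restriction be numerically trivial.
\end{lem}

\begin{proof}
By finite presentation, a power of $\mathfrak L$ is trivial modulo some nonzero $\varpi\in\fm_C$. It therefore has transition functions in $1+\varpi\cO_{\mathfrak X}$. Their $p^n$-th powers lie in $1+p^2\cO_{\mathfrak X}$ for large $n$. For the last assertion, a numerically trivial line bundle on a proper scheme over $\overline{\F}_p$ is torsion.
\end{proof}

We need the following results on the completed structure sheaf $\hO$. For $D=\varnothing$ they are due to Scholze, Bhatt--Morrow--Scholze and Guo; see \cite{Sch,BMS,Guo}.

\begin{prop}\label{known}
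(i) \cite[Proposition 5.15]{Sha} For a log smooth rigid analytic variety over $C$, proper or not, there is a natural isomorphism of graded algebras $\bigoplus_iR^i\nu_*\hO\simeq\bigoplus_i\Omega^i_{\log}$.

(ii) \cite[proof of Theorem 5.13]{Sha} Under this isomorphism, the Bockstein operator of the sequence $0\to\hO\xrightarrow{t}\BBdr/t^2\to\hO\to0$ is the de Rham differential.

(iii) \cite[Propositions 5.21 and 5.25]{Sha} For proper $X$, there is an isomorphism $R\nu_*\hO\simeq\bigoplus_i\Omega^i_{\log}[-i]$ in the derived category of $\cO_X$-modules.
\end{prop}

Fix a line bundle $F$ and rational numbers $0\le b_i<1$. A local equation $x_i$ of $D_i$ has roots of every order locally on $X_{\ket}$. The functions $\prod x_i^{-b_i}$ generate an invertible module $\cO(\sum b_iD_i)$ on $X_{\ket}$, inside the sheaf of functions with poles along $D$. This module contains $\cO$ and does not depend on the choices. We put
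\begin{equation}\label{defN}
\cN:=F\otimes\cO\Bigl(\sum b_iD_i\Bigr)\otimes\hO ,
\end{equation}
an invertible $\hO$-module on $X_{\proket}$.

\begin{prop}\label{cohN}
The map $F\otimes\hO\to\cN$ induces an isomorphism $F\otimes R\nu_*\hO\simeq R\nu_*\cN$. Consequently
$$\dim_CH^n(X_{\proket},\cN)=\sum_{i+j=n}\dim_CH^j(X,\Omega^i_{\log}\otimes F).$$
\end{prop}

\begin{proof}
The first assertion is local. We may assume that $D$ is defined by $x_1\cdots x_s$, where the $x_i$ belong to a system of \'etale coordinates. Let $m$ be a common denominator of the $b_i$, and let $f:X'\to X$ be obtained by adjoining $y_i=x_i^{1/m}$. This is a Galois Kummer \'etale cover with group $G=\mu_m^s$. On $X'$, the sheaf $\cN$ comes from the ordinary line bundle $F'=f^*F\cdot\prod y_i^{-mb_i}$.

The sheaf of logarithmic $i$-forms on $X'$ is $f^*\Omega^i_{\log}$. Taking $G$-invariants is exact in characteristic $0$, so Proposition \ref{known}(i) and the projection formula give
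$$R^i\nu_*\cN\simeq\bigl(f_*(F'\otimes f^*\Omega^i_{\log})\bigr)^G\simeq(f_*F')^G\otimes\Omega^i_{\log}.$$
Since $0\le mb_i<m$, the inclusion $F\subset(f_*F')^G$ is an equality. This proves the first assertion. The second follows from Proposition \ref{known}(iii).
\end{proof}

\section{Characters and period sheaves}

The goal of this section is to deform $\cN$ to $\BBdr$ without losing cohomology.

\begin{thm}\label{lift}
Assume that $F+\sum b_iD_i$ is topologically torsion. There is an invertible $\BBdr$-module $\bM$ on $X_{\proket}$ such that $\bM/t\simeq\cN$ and every $H^n(X_{\proket},\bM)$ is a finite free $\Bdr$-module.
\end{thm}

\subsection{Definitions}

We use three groups of facts about $X_{\proket}$.

\begin{itemize}
\item[(a)] Log affinoid perfectoid objects form a basis. On such an object $U$, the ring $\hO^+(U)$ is $p$-adically complete and $p$-torsion free, and the higher cohomology of $\hO^+$ and $\hO^+/p^n$ is almost zero. The ring $\BBdr(U)$ is $t$-adically complete and $t$-torsion free, with quotient $\hO(U)$ modulo $t$, and $\BBdr$ has no higher cohomology on $U$. See \cite[Proposition 5.3.12, Theorem 5.4.3]{DLLZ1} and \cite[Proposition 2.2.4]{DLLZ2}.

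\item[(b)] A sheaf on $X_{\ket}$ has the same cohomology on $X_{\proket}$. There is a basis of $X_{\proket}$ on which all $p$-torsion local systems from $X_{\ket}$ have no higher cohomology. See \cite[Propositions 5.1.7 and 5.3.13]{DLLZ1}.

\item[(c)] For an $\F_p$-local system $\mathbb V$ on $X_{\ket}$, the complex $\rg(X_{\ket},\mathbb V)$ is perfect, and
$$\rg(X_{\ket},\mathbb V)\otimes_{\F_p}\cO_C/p\to\rg(X_{\ket},\mathbb V\otimes_{\F_p}\cO^+/p)$$
is an almost isomorphism. This is the primitive comparison theorem \cite[Theorem 6.2.1]{DLLZ1}, which extends \cite[Theorem 5.1]{Sch}.
\end{itemize}

Let $O$ be the ring of integers of a finite extension of $\Q_p$ inside $C$, with residue field $\F$. Put $\Lambda=O[[T_1,\dots,T_r]]$, with maximal ideal $\fm_\Lambda$. Let $\underline\Lambda$ be the sheaf of continuous $\Lambda$-valued functions on $X_{\proket}$. A continuous character $\rho:\pi\to\Lambda^\times$ defines an invertible $\underline\Lambda$-module
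$$\bL=\varprojlim_n\bL_n,$$
where $\bL_n$ is the finite local system given by $\rho$ modulo $\fm_\Lambda^n$.

A continuous $O$-algebra homomorphism $x:\Lambda\to\cO_C$ induces a map $\underline\Lambda\to\hO^+$. We write
$$\cN_x^+=\bL\otimes_{\underline\Lambda}\hO^+,\qquad \cN_x=\bL\otimes_{\underline\Lambda}\hO.$$

Call a homomorphism $\tilde x:\Lambda\to\Bdr$ \emph{continuous} if it is continuous into each of the $\Q_p$-Banach algebras $\Bdr/t^N$. Such a homomorphism induces a map $\underline\Lambda\to\BBdr$. Indeed, for $U$ as in (a), a continuous function $|U|\to\Bdr/t^N$ is a uniform limit of locally constant functions, so it defines an element of the Banach algebra $\BBdr(U)/t^N$.

\subsection{Comparison with coefficients in $\Lambda$}

\begin{prop}\label{comparison}
The complex $P=\rg(X_{\proket},\bL)$ is perfect over $\Lambda$. For every $x$ as above, the natural map
$$P\otimes_{\Lambda,x}C\to\rg(X_{\proket},\cN_x)$$
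is an isomorphism.
\end{prop}

\begin{proof}
By (b) and \cite[Lemma 3.18]{Sch}, we have $\bL=R\varprojlim\bL_n$. Hence $P$ is derived $\fm_\Lambda$-complete. A regular system of parameters of $\Lambda$ is a regular sequence on $\underline\Lambda$, because taking continuous functions on a profinite set is exact on profinite abelian groups. The Koszul resolution therefore gives
$$P\otimes_\Lambda\F\simeq\rg(X_{\ket},\bL_1).$$
This is perfect by (c), so $P$ is perfect by the derived Nakayama lemma.

Let $Q$ be the cone of $P\otimes_{\Lambda,x}\cO_C\to\rg(X_{\proket},\cN_x^+)$. Choose $\varpi=p^{1/e}$ with $e$ so large that $x(\fm_\Lambda)\subset\varpi\cO_C$. Then $Q/\varpi$ is the cone of
$$\rg(X_{\ket},\bL_1)\otimes_{\F}\cO_C/\varpi\to\rg(X_{\ket},\bL_1\otimes_{\F}\cO^+/\varpi).$$
Let $Q'$ be the cone of the same map with $\otimes_{\F_p}$ in place of $\otimes_{\F}$. Since $\F$ is \'etale over $\F_p$, the complex $Q/\varpi$ is a direct summand of $Q'$.

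The cone of the map in (c), for $\mathbb V=\bL_1$, is an iterated extension of $e$ copies of $Q'$. If $Q'$ were not almost zero, its first cohomology group that is not almost zero would almost inject into the cohomology of this cone, contradicting (c). Thus $Q/\varpi$ is almost zero, and so is $Q/p^n$ for every $n$.

By (a) and the perfectness of $P$, the map $Q\to R\varprojlim Q/p^n$ is an almost isomorphism. So $Q$ is almost zero. Inverting $p$ commutes with cohomology on the quasi-compact and quasi-separated space $X$, and the result follows.
\end{proof}

The next lemma is a logarithmic form of a known construction; compare \cite{DW,Wur,Heu}.

\begin{lem}\label{character}
If $F+\sum b_iD_i$ is topologically torsion, then $\cN\simeq\cN_x$ for some $\Lambda$, $\rho$ and $x$.
\end{lem}

\begin{proof}
By (a), the map $f\mapsto\exp(p^2f)$ identifies $\hO^+$ with $1+p^2\hO^+$. So there are $m\ge1$ and $c\in H^1(X_{\proket},\hO^+)$ such that
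$$[\cN^{\otimes m}]=\exp(p^2c)\quad\text{in }H^1(X_{\proket},\hO^\times).$$
Proposition \ref{comparison}, for $\Lambda=\Z_p$ and the trivial character, gives
$$H^1(X_{\proket},\hO^+)[1/p]=\operatorname{Hom}_{\mathrm{cont}}(\pi,\Z_p)\otimes_{\Z_p}C.$$
After multiplying $m$ and $c$ by a power of $p$, we can therefore write $c=\sum_{j=1}^rc_je_j$, with $c_j\in\cO_C$ and continuous homomorphisms $e_j:\pi\to\Z_p$.

Choose $\tau_j\in\fm_C$ with $(1+\tau_j)^m=\exp(p^2c_j)$. Let $O$ be the ring of integers of $\Q_p(\mu_m)$. Define $x:\Lambda\to\cO_C$ by $x(T_j)=\tau_j$, and put
$$\rho'=\prod_j(1+T_j)^{e_j}.$$
The invertible $\hO$-module $\cN'$ attached to $\rho'$ and $x$ satisfies $\cN'^{\otimes m}\simeq\cN^{\otimes m}$.

The Kummer sequence $1\to\mu_m\to\hO^\times\to\hO^\times\to1$ is exact. For surjectivity, a unit of $\hO$ is locally the product of a unit defined at finite level and a unit close to $1$, and both have $m$-th roots locally. Hence $\cN\otimes\cN'^{-1}$ comes from a character $\psi:\pi\to\mu_m$. We take $\rho=\psi\rho'$.
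\end{proof}

\subsection{Lifting characters to $\Bdr$}

\begin{lem}\label{generic}
Every continuous $O$-algebra homomorphism $x:\Lambda\to\cO_C$ has a continuous lift $\tilde x:\Lambda\to\Bdr$ that factors through a subfield of $\Bdr$.
\end{lem}

\begin{proof}
The ring $S=\Lambda/\ker x$ is a complete local domain of characteristic $0$. By the Cohen structure theorem, it is finite over a subring $S_0=O[[Y_1,\dots,Y_e]]$. Write $x(Y_i)=\theta([y_i])$ with $y_i\in\fm_{C^\flat}$. The canonical embedding $O\subset\Bdr$ and the assignment $Y_i\mapsto[y_i]\in A_{\inf}$ define a continuous homomorphism $S_0\to\Bdr$ lifting $x$.

Since $x$ is injective on $S$, every nonzero element of $S_0$ is sent to a unit of $\Bdr$. So this homomorphism extends to $\Frac S_0$. The extension $\Frac S/\Frac S_0$ is finite and separable. By Hensel's lemma, the embedding $x:\Frac S\to C$ lifts to an embedding $\Frac S\to\Bdr$ over $\Frac S_0$.

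The restriction of this embedding to $S$ is $S_0$-linear, and the topology of $S$ is that of a finite $S_0$-module. It is therefore continuous. Let $\tilde x$ be its composite with $\Lambda\to S$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lift}]
Take $\Lambda$, $\rho$ and $x$ from Lemma \ref{character}, and $\tilde x$ from Lemma \ref{generic}. Put
$$\bM=\bL\otimes_{\underline\Lambda,\tilde x}\BBdr.$$
Then $\bM/t\simeq\cN$. The map $\bL\to\bM$ induces
$$P\otimes_{\Lambda,\tilde x}\Bdr\to\rg(X_{\proket},\bM).$$
The source is perfect, and the target is derived $t$-complete by (a). The map is an isomorphism modulo $t$ by Proposition \ref{comparison}, so it is an isomorphism.

Since $\tilde x$ factors through a field, the source is the scalar extension of a perfect complex of vector spaces. Its cohomology groups are thus finite free.
\end{proof}

\section{Degeneration of the twisted Hodge--log de Rham spectral sequence}

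We now prove Theorem \ref{degeneration}. Throughout this section, $\cN$ is given by \eqref{defN} and $\bM$ is as in Theorem \ref{lift}.

\subsection{Preliminary: d\'ecalage}

Let $\mathcal K\in D^{\ge0}(X_{\et},\Bdr)$ be a complex such that $\mathcal H^0(\mathcal K)$ has no $t$-torsion. We need two properties of $L\eta_t\mathcal K$.

\begin{prop}\label{leta}
(i) \cite[Lemmas 6.4 and 6.10]{BMS} The complex $L\eta_t\mathcal K$ lies in $D^{\ge0}$. There is a natural map $L\eta_t\mathcal K\to\mathcal K$, which is an isomorphism after inverting $t$.

(ii) \cite[Proposition 6.12]{BMS} The complex $(L\eta_t\mathcal K)/t$ is represented by the complex with terms $\mathcal H^i(\mathcal K/t)$ whose differential is the Bockstein operator $\beta$.
\end{prop}

\subsection{The connection}

From now on, let $\mathcal K=R\nu_*\bM$. By Propositions \ref{known}(i) and \ref{cohN}, cup product gives
$$\Omega^i_{\log}\otimes F\simeq R^i\nu_*\cN=\mathcal H^i(\mathcal K/t).$$

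\begin{lem}\label{connection}
The Bockstein operator $\nabla:=\beta:F\to\Omega^1_{\log}\otimes F$ is an integrable logarithmic connection, and
$$(L\eta_t\mathcal K)/t\simeq(\Omega^\bullet_{\log}\otimes F,\nabla).$$
\end{lem}

\begin{proof}
The operator $\beta$ is $C$-linear. Since $\bM/t^2$ is a module over $\BBdr/t^2$, the Bockstein operators of these two sheaves satisfy the Leibniz rule for cup product. By Proposition \ref{known}(ii), this reads
$$\beta(\alpha\otimes f)=d\alpha\otimes f+(-1)^i\alpha\wedge\beta(f)$$
for local sections $\alpha$ of $\Omega^i_{\log}$ and $f$ of $F$. So $\nabla$ is a connection, and $\beta$ is its extension to forms of all degrees. It is integrable because $\beta^2=0$. The last assertion is Proposition \ref{leta}(ii).
\end{proof}

\subsection{Proof of Theorem \ref{degeneration}}

Fix $n$, and put
$$h=\sum_{i+j=n}\dim_CH^j(X,\Omega^i_{\log}\otimes F).$$
All the cohomology groups of $\bM$ are free, so $H^n(X_{\proket},\bM)/t\simeq H^n(X_{\proket},\cN)$. By Proposition \ref{cohN}, the module $H^n(X_{\proket},\bM)$ is free of rank $h$.

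Let $H=H^n(X_{\et},L\eta_t\mathcal K)$. The space $X$ is quasi-compact and quasi-separated, so Proposition \ref{leta}(i) shows that $H\to H^n(X_{\proket},\bM)$ is bijective after inverting $t$. Its image is a submodule of full rank in a finite free module over a discrete valuation ring. The image is therefore free of rank $h$, and $\dim_CH/tH\ge h$.

On the other hand, Lemma \ref{connection} gives an injection
$$H/tH\hookrightarrow H^n\bigl(X,(\Omega^\bullet_{\log}\otimes F,\nabla)\bigr).$$
Here we use that coherent sheaves have the same cohomology in the \'etale and the analytic topology. Thus the abutment of the spectral sequence has dimension at least $h$ in degree $n$, while the $E_1$-page has dimension exactly $h$ in that degree. As this holds for every $n$, all differentials vanish. \qed

\section{Deformations of Calabi--Yau varieties}

In this section we prove Theorem \ref{main} and Corollary \ref{versal}, and we give the two examples announced in the introduction.

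\subsection{Preliminary: Batalin--Vilkovisky algebras}

For an Artin local $C$-algebra $A$, let $\Def_{X,D}(A)$ be the set of isomorphism classes of smooth deformations of $X$ over $A$ together with a relative strictly normal crossing divisor extending $D$.

Fix a finite affinoid covering $\mathcal U=(U_i)$ of $X$. Coherent sheaves are acyclic on affinoids, so every deformation is trivial over each $U_i$. The automorphisms of the trivial deformation form the sheaf $\exp(\cT\otimes\fm_A)$. Hence
\begin{equation}\label{cech}
\Def_{X,D}(A)=\check H^1\bigl(\mathcal U,\exp(\cT\otimes\fm_A)\bigr).
\end{equation}

For a sheaf $\mathcal G$ of $C$-vector spaces, let $\Tot(\mathcal G)$ be the Thom--Whitney totalization of its \v Cech diagram on $\mathcal U$. It is functorially quasi-isomorphic to the \v Cech complex, and it inherits products, brackets and linear operators from $\mathcal G$. The Lie algebras in Theorem \ref{main}(i) are $\Tot(\cT)$ and $\Tot(\bigwedge^\bullet\cT)[1]$, the latter with the Schouten bracket. By \cite{Hin,FMM}, the functor \eqref{cech} is the deformation functor of $\Tot(\cT)$.

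A \emph{dg Batalin--Vilkovisky algebra} is a commutative differential graded algebra $(\mathfrak B,\partial)$ with an operator $\delta$ of degree $-1$ and order at most two, such that $\delta(1)=0$, $\delta^2=0$ and $\partial\delta+\delta\partial=0$. The failure of $\delta$ to be a derivation is a Lie bracket on $\mathfrak B[1]$.

\begin{prop}[{\cite[Proposition 4.11, Theorem 4.14]{KKP}, \cite[Section 6]{Iac}}]\label{bv}
Let $(\mathfrak B,\partial,\delta)$ be a dg Batalin--Vilkovisky algebra in characteristic $0$. Assume that every $\partial$-cocycle $z_0$ extends to a sequence $(z_n)_{n\ge0}$ with $\delta z_n=\partial z_{n+1}$. Then $\mathfrak B[1]$ is homotopy abelian. So is every dg Lie algebra that has a morphism to $\mathfrak B[1]$ which is injective on cohomology.
\end{prop}

\begin{proof}[Proof of Theorem \ref{main}(i)]
Put $F=\det\cT=\cO_X(-K_X-D)$ and $b_i=1-a_i$. Then $0\le b_i<1$, and
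$$F+\sum b_iD_i=-\Bigl(K_X+\sum a_iD_i\Bigr)$$
is topologically torsion. Let $\nabla$ be the connection given by Theorem \ref{degeneration}. Through the contraction isomorphisms
$$\textstyle\bigwedge^i\cT\simeq\Omega^{d-i}_{\log}\otimes F,$$
it defines an operator $\delta:\bigwedge^i\cT\to\bigwedge^{i-1}\cT$ with $\delta^2=0$.

This operator has order at most two and generates the Schouten bracket; compare Koszul \cite{Kos}. To see this, choose a local logarithmic volume form and write $\nabla=d+\alpha\wedge$. The operator $d$ corresponds to the divergence, which generates the Schouten bracket by the Tian--Todorov lemma. The operator $\al\pha\wedge$ corresponds, up to sign, to contraction with $\alpha$. That is a derivation, so it does not change the bracket.

It follows that $\mathfrak B=\Tot(\bigwedge^\bullet\cT)$ is a dg Batalin--Vilkovisky algebra. Up to reindexing, the spectral sequence of the bounded double complex $(\mathfrak B,\partial,\delta)$ is the one in Theorem \ref{degeneration}. Its degeneration says that every bihomogeneous $\partial$-cocycle is the leading term of a cocycle of the total complex. Up to signs, this is the hypothesis of Proposition \ref{bv}.

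Finally, $\Tot(\cT)$ is a dg Lie subalgebra of $\mathfrak B[1]$ and a direct summand as a complex. So both are homotopy abelian, and $\Def_{X,D}$ is smooth.
\end{proof}

\subsection{Convergence of the Kuranishi family}

The following proof is an ultrametric form of the majorant method of Kodaira, Nirenberg and Spencer \cite{KNS}.

\begin{proof}[Proof of Theorem \ref{main}(ii)]
Choose a formal model $\mathfrak X$ of $X$. It is proper, since a morphism of admissible formal schemes is proper if and only if its generic fibre is \cite[Corollary 4.4]{Tem}. Take for $\mathcal U$ the generic fibre of a finite affine covering $(\mathfrak U_i)$ of $\mathfrak X$.

For each intersection $U_I$, give $\cO(U_I)$ the norm defined by the lattice $\cO(\mathfrak U_I)$, and give $\cT(U_I)$ the operator norm. The \v Cech complex $(\mathfrak g^\bullet,\partial)$ of $\cT$ is then a complex of Banach spaces. Its cohomology is finite dimensional by Kiehl's theorem, so $\partial$ has closed image. By the open mapping theorem, there is $c\ge1$ such that every $z\in\partial\mathfrak g^1$ has a preimage of norm at most $c\|z\|$.

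Choose $M\ge|p|^{-1}$ such that all restriction maps between the spaces $\cT(U_I)$ have norm at most $|p|M$. Put $\varepsilon=1/(cM^2)$.

Let $h=\dim_CH^1(X,\cT)$ and $s=(s_1,\dots,s_h)$. We construct a series $v=\sum_{|\alpha|\ge1}v_\alpha s^\alpha$, with coefficients in $\mathfrak g^1$, and a number $\lambda>0$ such that
\begin{equation}\label{cocycle}
\exp(v_{ij})\exp(v_{jk})\exp(-v_{ik})=1,\qquad\|v_\alpha\|\le\varepsilon\lambda^{|\alpha|}.
\end{equation}
For the linear terms, take cocycles representing a basis of $H^1(X,\cT)$, and take $\lambda$ large enough for the inequality to hold.

Suppose that $n\ge2$ and that the terms of degree less than $n$ have been chosen, so that the equation holds modulo $(s)^n$. With these terms alone, the product in \eqref{cocycle} is
$$1+\sum_{|\alpha|=n}o_\alpha s^\alpha \quad\text{modulo }(s)^{n+1}.$$
Adding terms $v_\alpha s^\alpha$ of degree $n$ replaces $o_\alpha$ by $o_\alpha+\partial v_\alpha$. The functor \eqref{cech} is smooth by (i), and changes of trivialization lift along surjections of Artin rings. So our cocycle lifts, which means that each $o_\alpha$ lies in $\partial\mathfrak g^1$.

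As an operator on $\cO(U_{ijk})$, the element $o_\alpha$ is a sum of products of $l\ge2$ earlier coefficients. The degrees of these coefficients add up to $n$, and the product is divided by a number $\pm l_1!\,l_2!\,l_3!$ with $l_1+l_2+l_3=l$. This number has absolute value at least $|p|^l$. Since $M\varepsilon\le1$, we get
$$\|o_\alpha\|\le\max_{l\ge2}(M\varepsilon)^l\lambda^n=(M\varepsilon)^2\lambda^n.$$
We can therefore solve $\partial v_\alpha=-o_\alpha$ with
$$\|v_\alpha\|\le cM^2\varepsilon^2\lambda^n=\varepsilon\lambda^n.$$
This completes the induction.

Now replace $s$ by $p^Ns$ for large $N$. The coefficients of $v_{ij}$, and of its restrictions, then tend to zero and have norm less than $|p|^2$. So $\exp(v_{ij})$ is an automorphism of $\mathfrak U_{ij}\times\Spf\cO_C\langle s\rangle$ that is congruent to the identity modulo $p$. By \eqref{cocycle}, these automorphisms glue the formal schemes $\mathfrak U_i\times\Spf\cO_C\langle s\rangle$.

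The glued formal scheme agrees modulo $p$ with $\mathfrak X\times\Spf\cO_C\langle s\rangle$, so it is proper over $\cO_C\langle s\rangle$. Its generic fibre is proper over the polydisc, and it is smooth because it is locally a product. The automorphisms preserve each $D_i$, so the divisors glue as well. The Kodaira--Spencer map at the origin is bijective by the choice of the linear terms.
\end{proof}

\subsection{Deformation rings of varieties in characteristic $p$}

\begin{proof}[Proof of Corollary \ref{versal}]
Let $\mathfrak n$ be a maximal ideal of $R[1/p]$. Its residue field $K$ is finite over $W(k)[1/p]$. The map $R\to\cO_K$ gives a smooth proper formal lift $\mathfrak X$ of $X_0$, with generic fibre $X_K$. By Lemma \ref{model}, the canonical bundle of $X_C$ is topologically torsion. So $X_C$ is unobstructed by Theorem \ref{main}. Obstruction classes commute with extension of the base field, so $X_K$ is unobstructed too.

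We show that the completion of $R[1/p]$ at $\mathfrak n$ is formally smooth over $K$. Let $A'\to A$ be a small extension of Artin local $K$-algebras with residue field $K$, and let $I$ be its kernel. We must lift to $A'$ a given $W(k)$-algebra homomorphism $R\to A$ that lifts $R\to K$.

The image of $R$ in $A$ is finite over $W(k)$. So it lies in a finite $\cO_K$-subalgebra $A_0$ with $A_0[1/p]=A$. Choose a finite $\cO_K$-subalgebra $A_0'\subset A'$ that maps onto $A_0$ and satisfies $A_0'[1/p]=A'$. Put $I_0=I\cap A_0'$.

The map $R\to A_0$ defines a smooth formal scheme $\mathfrak X_{A_0}$. The obstruction to lifting it to $A_0'$ lies in
$$H^2(\mathfrak X,T_{\mathfrak X})\otimes_{\cO_K}I_0.$$
After inverting $p$, this class becomes the obstruction to lifting a deformation of $X_K$ from $A$ to $A'$, which is zero. It is thus killed by some $p^N$. If we replace $A_0'$ by the subalgebra $A_0'+p^{-N}I_0$, the obstruction vanishes, and $\mathfrak X_{A_0}$ lifts.

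The map $A_0'\to A_0$ is a surjection of complete noetherian local $W(k)$-algebras with residue field $k$. By versality, $R\to A_0$ lifts to $A_0'\subset A'$, as required.
\end{proof}

\subsection{Examples}

The first example is a suspension, like the complex examples of \cite{Mag}. Its fibre is a formal lift of a supersingular abelian surface. Formal abelian schemes with an unbalanced action on the Lie algebra were used by Petrov \cite{Pet} to violate Hodge symmetry.

\begin{prop}\label{nontorsion}
There is a smooth proper rigid analytic threefold over $C$ whose canonical bundle is topologically torsion and has infinite order.
\end{prop}

\begin{proof}
Let $\mathfrak o$ be the ring of integers of a real quadratic field in which $p$ is inert, and let $u\in\mathfrak o^\times$ have infinite order. Identify $\mathfrak o\otimes\Z_p$ with $\Z_{p^2}\subset W(\overline\F_p)$. Let $G$ be a Lubin--Tate $p$-divisible group for $\Z_{p^2}$ over $W(\overline\F_p)$. Its reduction $G_0$ is isomorphic to $E_0[p^\infty]$, where $E_0$ is a supersingular elliptic curve.

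Let $\mathfrak o$ act on $E_0^2$ through an embedding $\mathfrak o\subset M_2(\Z)$, and let it act diagonally on $G_0^2$. By the Skolem--Noether theorem, there is an $\mathfrak o$-linear isogeny $E_0^2[p^\infty]\to G_0^2$. The quotient of $E_0^2$ by its kernel is an abelian surface with an action of $\mathfrak o$, whose $p$-divisible group is equivariantly isomorphic to $G_0^2$. By the Serre--Tate theorem, it lifts to a formal abelian scheme with an action of $\mathfrak o$ and with $p$-divisible group $G^2$. Let $A$ be the generic fibre of this lift over $C$. The automorphism $u$ multiplies a volume form $\omega_A$ by $u^2$.

Let $X$ be the quotient of $A\times\mathbb G_m^{\mathrm{an}}$ by the group generated by $(a,z)\mapsto(ua,pz)$. It is a locally trivial bundle with fibre $A$ over the Tate curve, so it is smooth and proper. The form $\omega=\omega_A\wedge dz/z$ shows that the canonical bundle of $X$ has transition functions in $u^{2\Z}$. A power of $u$ lies in $1+p^2\Z_{p^2}$, so this bundle is topologically torsion.

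A trivialization of its $n$-th power would pull back to an invariant form $cz^j\omega^{\otimes n}$ with $c\in C^\times$ and $j\in\Z$, since every unit on $A\times\mathbb G_m^{\mathrm{an}}$ has the form $cz^j$. Invariance gives $p^ju^{2n}=1$. Hence $j=0$ and $n=0$.
\end{proof}

\begin{prop}\label{obstructed}
There is a smooth proper rigid analytic threefold over $C$ with obstructed deformations, whose canonical bundle has an integrable connection and lies in a connected family of line bundles containing the trivial one.
\end{prop}

\begin{proof}
Let $S=(\mathbb A^{2,\mathrm{an}}\setminus\{0\})/p^\Z$ be the Hopf surface, let $E$ be an elliptic curve, and put $X=S\times E$. The characters of the covering group $\Z$ give a family of flat line bundles on $X$, parametrized by $\mathbb G_m^{\mathrm{an}}$. This family contains the canonical bundle, because the generator multiplies $dz_1\wedge dz_2$ by $p^2$.

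Every vector field on $\mathbb A^{2,\mathrm{an}}\setminus\{0\}$ extends over the origin. Taking the linear part shows that the space $\mathfrak{gl}_2$ of linear vector fields is a $\Z$-equivariant direct summand of the space $V$ of all vector fields, with trivial action. We obtain injections
$$\mathfrak{gl}_2=H^1(\Z,\mathfrak{gl}_2)\hookrightarrow H^1(\Z,V)\hookrightarrow H^1(S,T_S).$$
The composite is $v\mapsto\alpha v$, where $\alpha\in H^1(S,\cO_S)$ is the class of the inclusion $\Z\to C$.

Choose $0\ne\gamma\in H^1(E,\cO_E)$ and $v,w\in\mathfrak{gl}_2$ with $[v,w]\ne0$. Put
$$\xi=\alpha v+\gamma w\in H^1(X,T_X).$$
The class $\alpha$ is represented by locally constant functions, and $\gamma$ by functions pulled back from $E$. Both are killed by $v$ and $w$. Hence
$$[\xi,\xi]=2\,\alpha\gamma\,[v,w].$$
This is nonzero in the K\"unneth summand $H^1(S,T_S)\otimes H^1(E,\cO_E)$ of $H^2(X,T_X)$. So the first order deformation $\xi$ does not extend to second order.
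\end{proof}

\begin{rem}
By the proof of Theorem \ref{main}(i), the anticanonical bundle of this threefold has no integrable connection whose Hodge--de Rham spectral sequence degenerates at $E_1$. So the hypothesis of Theorem \ref{degeneration} cannot be weakened to numerical triviality either.
\end{rem}

\end{document}
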